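\documentclass[12pt]{article}
\usepackage[a4paper,total={6.2in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{Sharp inequalities for arm probabilities in planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to multiplicative constants, the defect in the Harris-FKG inequality for a black and a white arm of length $n$ in critical planar percolation: it is $n^{-1/24}$. On the hexagonal lattice, the new ingredient is that the one-arm probability is comparable to $n^{-5/48}$, which removes the $o(1)$ from the theorem of Lawler, Schramm and Werner. For bond percolation on $\Z^2$, we compute the defect exactly on every cylinder of even circumference, in terms of the Pascal matrix. This proves the even case of a conjecture of Mitra and Nienhuis.
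\end{abstract}

\section*{Introduction}

We study two critical models. In the first, the faces of the hexagonal lattice are independently black or white with probability $1/2$, and $A_n(b)$ (resp.\ $A_n(w)$) is the event that a black (resp.\ white) path joins the hexagon at $0$ to the boundary of $[-n,n]^2$. The second is bond percolation on $\Z^2$ with parameter $1/2$. There, $A_n(b)$ asks for an open path from $0$ to that boundary, and $A_n(w)$ for a dual-open path from $(\frac12,\frac12)$ to it.

Radhakrishnan and Tassion \cite{RT} proved that for some $c>0$,
\[
\p[A_n(b)\cap A_n(w)]\le n^{-c}\,\p[A_n(b)]\,\p[A_n(w)].
\]
Gassmann and Manolescu \cite{GM} obtained such a bound at the same time for FK-percolation. Our first result is the optimal form of this inequality. We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants.

\begin{theorem}\label{thm:main}
In both models, for $n\ge10$,
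\begin{equation}\label{eq:main}
\p[A_n(b)\cap A_n(w)]\asymp n^{-1/24}\,\p[A_n(b)]\,\p[A_n(w)].
\end{equation}
More precisely, $\p[A_n(b)]\asymp\p[A_n(w)]\asymp n^{-5/48}$ and $\p[A_n(b)\cap A_n(w)]\asymp n^{-1/4}$.
\end{theorem}

\begin{remark}
On hexagons, the exponents found in \cite{LSW1,SW} give \eqref{eq:main} with $n^{-1/24+o(1)}$. Schramm \cite[Problem 3.1]{Sch} asked for arm estimates that are sharp up to constants. Du, Gao, Li and Zhuang \cite{DGLZ} provided them in the half-plane, and for two or more polychromatic arms in the plane. We use their two-arm estimate. To our knowledge the planar one-arm case had remained open, and it is the case we settle.
\end{remark}

\begin{remark}
On $\Z^2$, the values of the two exponents are announced in \cite{DKLM}. Preprints of OpenAI claim convergence of interfaces to $\mathrm{SLE}_6$ \cite{OA1}, and a pure-power normalisation of their length \cite{OA2}. Pei \cite{Pei} reports that Lemmas 5.4 and 5.5 of \cite{OA2} contain a constant-factor one-arm estimate and the two-arm exponent. We have not examined those proofs, and we claim no priority for the square-lattice half of Theorem~\ref{thm:main}. Our proof of that half is independent of these works and uses no scaling limit. What is new on $\Z^2$ is the exact formula below.
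\end{remark}

Our second result concerns the square lattice drawn diagonally on a cylinder. Let $L$ be even, and tile $(\mathbb R/L\Z)\times\mathbb R$ by unit squares. In each tile, two disjoint arcs pair the midpoints of the sides. The \emph{first type} of tile pairs left with top and bottom with right. The \emph{second type} pairs left with bottom and top with right. Under $\p_L$, the types are independent and uniform.

The corners of the tiles are alternately primal and dual vertices. Declaring open the diagonal of each tile that avoids the arcs gives critical bond percolation, and the arcs form the loops bounding its clusters. Fix a primal corner $o$ and an adjacent dual corner $o'$. Let $W(b)$ (resp.\ $W(w)$) be the event that the cluster of $o$ (resp.\ the dual cluster of $o'$) wraps around the cylinder. Let $N$ be the number of contractible loops surrounding $o$. Finally, set
\[
B=\left(\binom{j+k}{j}\right)_{0\le j,k<L},\qquad D_L(\theta)=e^{-\ii\theta L/2}\det(I+e^{\ii\theta}B).
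\]

\begin{theorem}\label{thm:cyl}
For every even $L$ and every $\theta$,
\begin{equation}\label{eq:MN}
\E_L[(2\cos\theta)^N]=D_L(\theta)/D_L(\pi/3).
\end{equation}
For $\theta\in[0,2\pi/3]$, this quantity is $\asymp L^{1/12-3\theta^2/(4\pi^2)}$. Moreover,
\begin{equation}\label{eq:exact}
\p_L[W(b)\cap W(w)]=\det\big(I-(B+B^{-1})^{-2}\big)^{1/2}\;\p_L[W(b)]\,\p_L[W(w)].
\end{equation}
\end{theorem}

Formula \eqref{eq:MN} was guessed from numerical data by Mitra and Nienhuis \cite{MN}. Its asymptotics were derived non-rigorously in \cite{MN,Mi}. The closest rigorous work we know is on the half-plane one-arm probability, which Ikhlef and Ponsaing \cite{IP} and Zhou \cite{Zh} estimate through an exact formula on a strip.

\begin{remark}
We do not prove that the ratio of the two sides of \eqref{eq:main} converges, and we do not treat the odd case of the conjecture in \cite{MN}.
\end{remark}

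\section{An exact Harris-FKG inequality on the cylinder}

In this section we prove Theorem~\ref{thm:cyl}. We give each column its own parameter, and identify the resulting rational function from its values on hyperplanes. This strategy and the polynomials of Lemma~\ref{lem:poly} come from Di Francesco, Zinn-Justin and Zuber \cite{DZ,DZZ}. We reprove what we need.

\subsection{Notation}

Let $L=2m$ and $q=e^{2\pi\ii/3}$. Cut the cylinder along the horizontal circle through $o$. Number the midpoints on this circle $1,\dots,L$, so that $o$ lies between $L$ and $1$. On the universal cover, the arcs below the cut induce a \emph{pattern}, that is, an $L$-periodic non-crossing perfect matching of $\Z$. We work in the vector space with the patterns as a basis.

For $i\in\Z/L\Z$, the operator $e_i$ matches $i$ with $i+1$ and joins their former partners, periodically. Any closed or infinite curve so created is erased. The operator $\iota_i$ inserts an arc $\{i,i+1\}$ into a pattern of period $L-2$.

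Fix a number $w$. Place a pattern $\sigma$ below the line and a pattern $\sigma'$ above it, let $N$ count the closed loops around $o$, and set $\langle\sigma',\sigma\rangle=w^N$. This defines a bilinear form, and for $1\le i<L$,
\begin{equation}\label{eq:form}
\langle e_i\sigma',\sigma\rangle=\langle\sigma',e_i\sigma\rangle,\qquad
\langle\iota_1\sigma',\iota_1\sigma\rangle=\langle\sigma',\sigma\rangle,\qquad
\langle\iota_L\sigma',\iota_L\sigma\rangle=w\langle\sigma',\sigma\rangle.
\end{equation}
Let $\sigma_0$ be the pattern with arcs $\{1-j,j\}$, $1\le j\le m$. We have $N\le m$, with equality only when $\sigma=\sigma'=\sigma_0$.

Define
\[
r(u)=\frac{q-u}{qu-1},\qquad \check R_i(u)=r(u)+(1-r(u))e_i .
\]
Then $\check R_i(u)\check R_i(1/u)=1$ and $\check R_i(q)=e_i$. As $u$ runs along the unit circle from $1$ to $q$, the value $r(u)$ decreases from $1$ to $0$, and $r(e^{\ii\pi/3})=1/2$.

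For $z=(z_1,\dots,z_L)$, let $T(z)$ be the operator that adds a row of tiles on top of a pattern. In column $j$, the first type has weight $r(z_j)$ and the second has weight $1-r(z_j)$. A row of alternating types produces the same pattern whatever lies below it. So when all weights are in $(0,1)$, $T(z)$ has a unique invariant vector $\Psi(z)$ whose entries sum to $1$. This vector is rational in $z$. When every $z_j$ equals $e^{\ii\pi/3}$, it is the law of the lower pattern under $\p_L$.

\subsection{Polynomial structure of the invariant vector}

Write $s_i$ for the exchange of $z_i$ and $z_{i+1}$, and $V(z)=\prod_{i<j}(z_i-qz_j)$.

\begin{lemma}\label{lem:poly}
Let $Z=V/\Psi_{\sigma_0}$ and $\Phi=Z\Psi$.
\begin{enumerate}
\item For $i\in\Z/L\Z$, we have $\Psi(s_iz)=\check R_i(z_{i+1}/z_i)\Psi(z)$.
\item The function $Z$ is symmetric. Both $Z$ and the entries of $\Phi$ are homogeneous polynomials of degree $L(L-1)/2$, and they vanish whenever two variables vanish.
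\item If $z_i=qz_{i+1}$, then $\Psi(z)=\iota_i\Psi(\hat z)$, where $\hat z$ omits $z_i$ and $z_{i+1}$. Furthermore,
\begin{equation}\label{eq:Zrec}
Z(qx,x,\hat z)=(1-q^2)q^{L-2}x\prod_{j\ge3}(z_j-q^2x)^2\;Z(\hat z).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Read from its left and bottom sides to its top and right sides, a tile in column $j$ is $\check R(z_j)$. Expanding with $e_i^2=e_i$ and $e_ie_{i\pm1}e_i=e_i$, one checks the Yang-Baxter equation
\[
\check R_1(u)\check R_2(uv)\check R_1(v)=\check R_2(v)\check R_1(uv)\check R_2(u).
\]
With $u=z_{i+1}/z_i$ and $v=z_i$, it gives $\check R_i(u)T(z)=T(s_iz)\check R_i(u)$. Since $\check R_i$ preserves the sum of the entries, the first item follows from uniqueness.

If $\sigma$ contains the arc $\{i,i+1\}$, the first item reads
\begin{equation}\label{eq:div}
\sum_{\tau\ne\sigma:\ e_i\tau=\sigma}\Psi_\tau=q(z_i-qz_{i+1})\,\frac{\Psi_\sigma-\Psi_\sigma\circ s_i}{z_i-z_{i+1}}.
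\end{equation}
We claim that these relations express every entry through those indexed by rotations of $\sigma_0$. Encode a pattern by its \emph{height}, the number of arcs covering each gap. This is a periodic walk with steps $\pm1$ and minimum $0$. We use downward induction on its area over one period.

A pattern $\tau$ that is not a rotation of $\sigma_0$ has at least two local minima per period. Choose one, between $i$ and $i+1$, that is not the only zero of the period. Then $\sigma=e_i\tau$ is obtained by raising this height by $2$, so it has larger area. Any further preimage of $\sigma$ has two equal steps at $i$ and $i+1$. On such a pattern $e_i$ lowers an interval of heights by $2$, so its area exceeds that of $\sigma$. Thus \eqref{eq:div} expresses $\Psi_\tau$ through patterns of larger area, which proves the claim.

Rotating a pattern amounts to rotating the variables, so the claim shows that $\Psi_{\sigma_0}\not\equiv0$. For $1\le i<L$, the pattern $\sigma_0$ has no arc $\{i,i+1\}$. Hence $\Psi_{\sigma_0}\circ s_i=r(z_{i+1}/z_i)\Psi_{\sigma_0}$. The polynomial $V$ obeys the same relation, so $Z$ is symmetric and $\Phi$ also satisfies \eqref{eq:div}. The properties in the second item hold for $\Phi_{\sigma_0}=V$ and its rotations, and the operator on the right of \eqref{eq:div} preserves them. They therefore hold for all $\Phi_\sigma$, and for $Z=\sum_\sigma\Phi_\sigma$.

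Finally, take $(z_i,z_{i+1})=(q,1)$, with the other weights in $(0,1)$. Tile $i$ is then of the second type and tile $i+1$ of the first. So $T(z)$ maps into the range of $\iota_i$, and $T(z)\iota_i=\iota_iT(\hat z)$. The invariant vector is still unique, so $\Psi$ is regular at this point and equals $\iota_i\Psi(\hat z)$. By homogeneity, this identity extends to the hyperplane $z_i=qz_{i+1}$. For $i=L$, its $\sigma_0$ entry gives $Z(z)/Z(\hat z)=V(z)/V(\hat z)$ when $z_L=qz_1$. This is \eqref{eq:Zrec}, by symmetry of $Z$.
\end{proof}

\subsection{A general formula for the nesting number}

Let $\Psi'(z)$ be the mirror image about $o$ of $\Psi(z_L,\dots,z_1)$. By Lemma~\ref{lem:poly}, we have $\Psi'(s_iz)=\check R_i(z_i/z_{i+1})\Psi'(z)$, and $\Psi'(z)=\iota_i\Psi'(\hat z)$ when $z_{i+1}=qz_i$. Define
\[
G(z)=\langle\Psi'(z),\Psi(z)\rangle .
\]
The two half-cylinders are independent, so $G=\E_L[w^N]$ when every $z_j$ equals $e^{\ii\pi/3}$. Write $w=\lambda+\lambda^{-1}$, let $U(z)=\prod_{i\ne j}(z_i-qz_j)$, and set
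\[
S(z)=\sum_{J\subset\{1,\dots,L\}}\lambda^{|J|-m}\prod_{i\in J,\ j\notin J}f(z_i,z_j),\qquad f(x,y)=\frac{(y-q^2x)^2}{(y-x)(y-qx)}.
\]
Sums of this shape are familiar from the form factor bootstrap \cite{BK}.

\begin{proposition}\label{prop:formula}
For every even $L$, we have $Z^2G=US$.
\end{proposition}

\begin{proof}
We use induction on $L$. For $L=0$, all four functions equal $1$.

\emph{Step 1: the two sides differ by a multiple of $U$.}
By \eqref{eq:form} and $\check R_i(u)\check R_i(1/u)=1$, the function $G$ is symmetric. So $Z^2G$ is a symmetric homogeneous polynomial of degree $L(L-1)$. The same is true of $US$, because its simple poles at $z_i=z_j$ cancel by symmetry.

Let $z=(qx,x,\hat z)$. Then $\Psi(z)=\iota_1\Psi(\hat z)=e_1\Psi(z)$ and $e_1\Psi'(z)=\Psi'(s_1z)=\iota_1\Psi'(\hat z)$. Hence \eqref{eq:form} gives
\begin{equation}\label{eq:Grec}
G(qx,x,\hat z)=G(\hat z).
\end{equation}
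On this hyperplane, only the sets with $2\in J$ and $1\notin J$ contribute to $US$. An index $j\ge3$ contributes the same factor whether or not it is in $J$, since
\[
f(x,z_j)=f(z_j,qx)=\frac{(z_j-q^2x)^2}{(z_j-x)(z_j-qx)}.
\]
Multiplying out, we get
\[
(US)(qx,x,\hat z)=(1-q^2)^2q^{2(L-2)}x^2\prod_{j\ge3}(z_j-q^2x)^4\;(US)(\hat z).
\]
By \eqref{eq:Zrec}, \eqref{eq:Grec} and the induction hypothesis, $Z^2G-US$ vanishes when $z_1=qz_2$. By symmetry it is divisible by $U$. Comparing degrees, $Z^2G/U-S$ does not depend on $z$.

\emph{Step 2: a limit of $G$.}
Take $z=(\eps x,\eps y,\hat z)$ and let $\eps\to0$. By Lemma~\ref{lem:poly}, $\Phi/\eps$ and $Z/\eps$ converge to linear functions of $(x,y)$. The second is a multiple of $x+y$, and is non-zero by \eqref{eq:Zrec}. Therefore
\[
\Psi\to(1-\beta)X+\beta Y,\qquad \Psi'\to(1-\beta')X'+\beta'Y',
\]
where $X,Y,X',Y'$ depend only on $\hat z$, and
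\[
\beta=\frac{x-qy}{(1-q)(x+y)},\qquad\beta'=\frac{y-qx}{(1-q)(x+y)}.
\]
We have $(\beta,\beta')=(0,1)$ at $(x,y)=(q,1)$, and $(\beta,\beta')=(1,0)$ at $(x,y)=(1,q)$. Thus $X=\iota_1\Psi(\hat z)$ and $X'=\iota_1\Psi'(\hat z)$. With \eqref{eq:form} and \eqref{eq:Grec}, this gives
\[
\langle X',X\rangle=\langle Y',X\rangle=\langle X',Y\rangle=G(\hat z).
\]
To find $Y$ and $Y'$, move the variable $\eps y$ to position $L$ with the exchange relations, and apply the third item of Lemma~\ref{lem:poly} with $i=L$. In the limit,
\[
\check R_{L-1}(\infty)\cdots\check R_2(\infty)Y=\iota_L\Psi(\hat z),\qquad
\check R_{L-1}(0)\cdots\check R_2(0)Y'=\iota_L\Psi'(\hat z).
\]
Since $\check R_i(0)\check R_i(\infty)=1$, \eqref{eq:form} yields $\langle Y',Y\rangle=wG(\hat z)$. Altogether,
\[
G\to\big(1+(w-1)\beta\beta'\big)G(\hat z),\qquad \beta\beta'=\frac{x^2+xy+y^2}{3(x+y)^2}.
\]

\emph{Step 3: the multiple is zero.}
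The coefficient of $w^m$ in $G$ is $\Psi'_{\sigma_0}\Psi_{\sigma_0}=U/Z^2$. So $Z^2G/U$ is the polynomial $G$ normalised to be monic in $w$. By Step 2 and the induction hypothesis, it converges to
\[
\Big(w-1+\frac1{\beta\beta'}\Big)S(\hat z)=\big(w+f(x,y)+f(y,x)\big)S(\hat z)=S(x,y)S(\hat z).
\]
The function $S$ has the same limit, because $f(0,\cdot)=f(\cdot,0)=1$.
\end{proof}

\subsection{The Pascal determinant}

\begin{proof}[Proof of \eqref{eq:MN}]
Let $K_a$ be the matrix with entries $(1-a)/(z_i-az_j)$. We claim that
\begin{equation}\label{eq:cauchy}
\lambda^mS=\det(K_{q^2}+\lambda K_q)/\det K_{q^2}.
\end{equation}
Expand the numerator according to the set $J$ of columns taken from $K_q$. Each term is a Cauchy determinant, which we compare with $\det K_{q^2}$ using Cauchy's product formula. A pair $i\in J$, $j\notin J$ contributes
\[
\frac{z_j-q^2z_i}{z_j-z_i}\cdot\frac{z_j-q^2z_i}{z_j-qz_i}=f(z_i,z_j).
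\]
A pair inside $J$ contributes $q^{-1}\frac{(z_j-q^2z_i)(z_i-q^2z_j)}{(z_j-qz_i)(z_i-qz_j)}=1$. The remaining pairs and the diagonal also contribute $1$. This proves \eqref{eq:cauchy}.

Let $\mu(d\xi)=d\xi/\cosh\pi\xi$, so that $\int e^{s\xi}d\mu=1/\cos(s/2)$ for $|\operatorname{Re}s|<\pi$. Put $z_j=e^{t_j}$. After multiplication by $\sqrt{z_iz_j}$, the entries of $K_{q^2}$ and $K_q$ are respectively
\[
\frac{\sqrt3}2\int e^{\ii(t_i-t_j)\xi}\,e^{\pm\pi\xi/3}\,d\mu .
\]
Divide both determinants in \eqref{eq:cauchy} by $\prod_{i<j}(t_i-t_j)^2$ and let all $t_j$ tend to $0$, as in \cite{ICK}. When all the $z_j$ are equal, we obtain
\begin{equation}\label{eq:hankel}
\lambda^mS=\frac{H[e^{\pi\xi/3}+\lambda e^{-\pi\xi/3}]}{H[e^{\pi\xi/3}]},\qquad H[g]=\det\Big(\int\xi^{j+k}g\,d\mu\Big)_{0\le j,k<L}.
\end{equation}

For a non-real $a$ with $|a|=1$, the Meixner-Pollaczek polynomials are defined by
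\[
\sum_jQ^a_j(\xi)x^j=(1-ax)^{-1/2+\ii\xi}(1-\bar ax)^{-1/2-\ii\xi}.
\]
The polynomial $Q_j^a$ has degree $j$. For small real $x,x'$ and real $s\in(-\pi,\pi)$, the formula for $\int e^{s\xi}d\mu$ gives
\begin{equation}\label{eq:gen}
\sum_{j,k}x^jx'^k\int Q^a_jQ^a_k\,e^{s\xi}d\mu=\frac1{\operatorname{Re}\big[e^{-\ii s/2}(1-ax)(1-ax')\big]}.
\end{equation}
Take $a=q$. The denominator equals $\frac{\sqrt3}2(1-xx')$ for $s=\pi/3$, and $\frac{\sqrt3}2(1+x+x')$ for $s=-\pi/3$. In the basis $(-1)^jQ_j^q$, the Gram matrices of the two weights are thus $\frac2{\sqrt3}I$ and $\frac2{\sqrt3}B$. Hence $S=D_L(\theta)$ for $\lambda=e^{\ii\theta}$.

By Proposition~\ref{prop:formula}, $\E_L[w^N]$ equals $S$ times a factor independent of $w$. That factor is fixed by taking $w=1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:exact}]
We have $W(b)=\{N=0\}$ almost surely. Let $N'$ be the analogue of $N$ at $o'$, which has the same law. If the loop passing between $o$ and $o'$ is contractible, then $|N-N'|=1$. Otherwise $N=N'=0$. As observed in \cite{MN}, this gives $\E_L[(-1)^N]=\p_L[N=N'=0]$. Consequently,
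\begin{equation}\label{eq:W}
\p_L[W(b)]=\p_L[W(w)]=\frac{D_L(\pi/2)}{D_L(\pi/3)},\qquad \p_L[W(b)\cap W(w)]=\frac{D_L(2\pi/3)}{D_L(\pi/3)}.
\end{equation}
The matrix $B$ is positive definite. For each of its eigenvalues $b$,
\[
\frac{|1+e^{\ii\pi/3}b|\,|1+e^{2\pi\ii/3}b|}{|1+\ii b|^2}=\big(1-(b+b^{-1})^{-2}\big)^{1/2}.
\]
Taking the product over the eigenvalues completes the proof.
\end{proof}

\subsection{Asymptotics of the determinant}

Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto the polynomials of degree less than $L$. We identify a bounded function with the corresponding multiplication operator. The rank-one argument in the next lemma is in the spirit of Breuer and Duits \cite{BD}.

\begin{lemma}\label{lem:trace}
Let $k$ be holomorphic near the strip $|\operatorname{Im}y|\le1/4$, with $|k(y)|\le Ce^{-|\operatorname{Re}y|}$ there. Then, with constants depending only on $C$,
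\[
\|(1-\Pi)k\Pi\|_{\mathrm{trace}}=O(1),\qquad \tr(\Pi k\Pi)=\frac{\log L}\pi\int_{\mathbb R}k(y)\,dy+O(1).
\]
\end{lemma}

\begin{proof}
If $p$ is a polynomial of degree less than $L$, then so is $(p(y)-p(z))/(z-y)$. So $(1-\Pi)(z-y)^{-1}\Pi$ has rank at most one, and norm at most $4$ when $|\operatorname{Im}z|=1/4$. Cauchy's formula on the boundary of the strip gives the first estimate.

By \eqref{eq:gen} with $a=\ii$ and $s=0$, the polynomials $Q_j^{\ii}$ are orthonormal. Put $a_j(k)=\int(Q_j^{\ii})^2k\,d\mu$, so that $\tr(\Pi k\Pi)=\sum_{j<L}a_j(k)$. Continued to $s=\ii t$, the denominator in \eqref{eq:gen} becomes $(1-xx')\cosh\frac t2-\ii(x+x')\sinh\frac t2$. Write $k(y)=\int\hat k(t)e^{\ii ty}dt$, where $\hat k$ is bounded, integrable and Lipschitz. Extracting the diagonal terms, we get for $\frac12\le\rho<1$
\[
\sum_j\rho^ja_j(k)=\int\frac{\hat k(t)\,dt}{\sqrt{(1-\rho)^2\cosh^2\frac t2+4\rho\sinh^2\frac t2}}=2\hat k(0)\log\frac1{1-\rho}+O(1).
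\]
Apply this to $k_0=1/\cosh y$, at $\rho=1-1/n$ and at $\rho^2$, and subtract. Since $a_j(k_0)\ge0$, we find that $\sum_{n\le j<2n}a_j(k_0)=O(1)$ uniformly in $n$. Also $|a_j(k)|=O(a_j(k_0))$. For $\rho=1-1/L$, summing over dyadic blocks then gives
\[
\sum_j|\mathbf 1_{j<L}-\rho^j|\,|a_j(k)|=O(1).
\]
As $\hat k(0)=\frac1{2\pi}\int k$, the second estimate follows.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:cyl}]
Let $\theta\in[0,2\pi/3]$, and substitute $\xi=3y/2$ in \eqref{eq:hankel}. Up to a factor independent of $\theta$, $D_L(\theta)$ is the Hankel determinant of the weight
\[
v(y)\,dy=\frac{\cosh((\pi y-\ii\theta)/2)}{\cosh(3\pi y/2)}\,dy .
\]
It is therefore proportional to $\det(\Pi g\Pi)$, computed on the range of $\Pi$, where $g=v\cosh\pi y$. We have $|g|\le1$ and $\operatorname{Re}g\ge1/4$, so $\|(\Pi g\Pi)^{-1}\|\le4$. Define
\[
\Lambda(k)=\tr\big[(\Pi g\Pi)^{-1}\Pi gk\Pi\big]=\tr(\Pi k\Pi)+\tr\big[(\Pi g\Pi)^{-1}\Pi g(1-\Pi)k\Pi\big].
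\]
Let $k_1=\tanh((\pi y-\ii\theta)/2)$ and $k_2=\tanh(3\pi y/2)$. Differentiating in $\theta$ gives $\partial_\theta\log D_L=-\frac\ii2\Lambda(k_1)$.

A Hankel determinant does not change when its weight is translated. Hence $\Lambda(v'/v)=0$, that is, $\Lambda(k_1)=3\Lambda(k_2)$. It follows that $\Lambda(k_1)=\frac32\Lambda(k_1-k_2)$. The function $k_1-k_2$ satisfies the hypotheses of Lemma~\ref{lem:trace} uniformly in $\theta$, and its integral is $-2\ii\theta/\pi$. We conclude that
\[
\partial_\theta\log D_L(\theta)=-\frac{3\theta}{2\pi^2}\log L+O(1).
\]
Integrating from $\pi/3$ to $\theta$ completes the proof.
\end{proof}

\section{Sharp inequalities for arm probabilities}

\subsection{Background on critical planar percolation}

From now on, $c$ and $C$ are positive absolute constants that may change from line to line, and $f\lesssim g$ means $f\le Cg$. Set $p_1(n)=\p[A_n(b)]$ and $p_2(n)=\p[A_n(b)\cap A_n(w)]$. By symmetry or duality, $\p[A_n(w)]\asymp p_1(n)$.

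\paragraph{Russo-Seymour-Welsh estimates and arm separation}
In both models, rectangles of bounded aspect ratio are crossed by each colour with probability at least $c$. Requiring two arms to be well separated, and to end on prescribed macroscopic parts of the boundary, costs a constant factor. Such arms can be prolonged through disjoint macroscopic corridors at a further constant cost. In particular $p_j(2n)\asymp p_j(n)$. See \cite{Ke,No}.

\paragraph{Known estimates on hexagons}
We use $p_1(n)=n^{-5/48+o(1)}$ from \cite{LSW1}, and $p_2(n)\asymp n^{-1/4}$ from \cite{DGLZ}.

\paragraph{Conformal maps}
We use Koebe's theorems and two standard estimates \cite[Chapter 3]{La}. First, let $\varphi$ map a simply connected domain conformally onto the unit disc $\mathbb D$, and let $R=|(\varphi^{-1})'(0)|$. Beurling's estimate gives, for every connected subset $X$ of the domain,
\begin{equation}\label{eq:beurling}
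\diam\varphi(X)\lesssim(\diam X/R)^{1/2}.
\end{equation}
Second, let $g$ map a simply connected domain $\mathbb D\setminus K$ conformally onto $\mathbb D$, with $g(0)=0$ and $g'(0)=e^t$. Suppose that $K$ lies within a small distance $\delta$ of $e^{\ii y_0}$. Then $t\lesssim\delta^2$ and $|g(z)-z|\lesssim\delta$. For $d=|e^{\ii y}-e^{\ii y_0}|\ge C\delta$, we also have
\begin{equation}\label{eq:loewner}
\arg g(e^{\ii y})=y+t\cot\frac{y-y_0}2+O(t\delta/d^2).
\end{equation}

\subsection{The square lattice}

\begin{proof}[Proof of Theorem~\ref{thm:main} on $\Z^2$]
A box of radius $cL$ around $o$ embeds in the cylinder, and a wrapping cluster must leave it. So $\p_L[W(b)]\lesssim p_1(L)$ and $\p_L[W(b)\cap W(w)]\lesssim p_2(L)$.

Conversely, at constant cost an open arm can be prolonged to a wrapping open circuit above the box. If two arms are present and well separated, the dual arm can at the same time be prolonged to a wrapping dual circuit below the box. Hence both bounds can be reversed. By \eqref{eq:W} and Theorem~\ref{thm:cyl} at $\theta=\pi/2$ and $\theta=2\pi/3$, we get $p_1(L)\asymp L^{-5/48}$ and $p_2(L)\asymp L^{-1/4}$. Since $\frac14-\frac5{24}=\frac1{24}$, this proves the theorem.
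\end{proof}

\subsection{Crossings of rough domains}

The rest of the paper concerns hexagons, which we take of unit size. A \emph{domain} is a finite union $D$ of closed hexagons that is homeomorphic to a closed disc. A point of $\partial D$ is \emph{simple} if it belongs to only one hexagon of $D$. Midpoints of boundary edges are examples. Boundary arcs are always closed and have simple endpoints, and we allow $\partial D$ itself as an arc.

The following conformal form of the Russo-Seymour-Welsh estimate is close to a result of Kemppainen and Smirnov \cite{KS}.

\begin{lemma}\label{lem:rsw}
Let $\varphi:D\to\overline{\mathbb D}$ be conformal, with $R=|(\varphi^{-1})'(0)|$. Let $x\in\overline{\mathbb D}$ and $R^{-1/4}\le s\le s'\le1$. The probability that the image of a monochromatic path in $D$ joins the circles of radii $s$ and $s'$ around $x$ is $\lesssim(s/s')^c$.
\end{lemma}

\begin{proof}
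Fix a large $K$, then a much larger $M$, and first suppose that $s'=Ms$. Let $\Gamma_u$ be the preimage of the circle of radius $u$ around $x$, and let $\ell=\inf_{s\le u\le s'}\diam\Gamma_u$. A path as in the statement meets every such $\Gamma_u$.

By \eqref{eq:beurling}, the path has diameter at least $K$. Suppose that its diameter is at most $K\ell$. Then every $\Gamma_u$ has length at least $\ell/2$ inside one disc of radius $(K+1)\ell$. The length-area inequality gives $(\ell/2)^2\log M\le2\pi^2(K+1)^2\ell^2$, which is false for large $M$.

So the path has diameter at least $K\max(\ell,1)$, and it meets a fixed set of diameter at most $2\max(\ell,1)$. For large $K$, such a monochromatic path exists with probability at most $1/2$. In general, use the annuli with radii $M^{2j}s$ and $M^{2j+1}s$. By \eqref{eq:beurling}, no hexagon has an image meeting two of them, so their crossing events are independent.
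\end{proof}

A \emph{state} is a pair $(D,I)$, where $D$ is a domain containing the hexagon at $0$ and $I$ is a boundary arc. Let $\varphi:D\to\overline{\mathbb D}$ be the conformal map with $\varphi(0)=0$ and $\varphi'(0)>0$. We associate three quantities with the state:
\begin{itemize}
\item the conformal radius $R=1/\varphi'(0)$,
\item the length $\vt\in(0,2\pi]$ of $\varphi(I)$,
\item the probability $h(D,I)$ that a black path in $D$ joins the hexagon at $0$ to $I$.
\end{itemize}
There exists $c_1\in(0,1/2]$ such that, for large $R$,
\begin{equation}\label{eq:h}
h(D,\partial D)\asymp p_1(R),\qquad h(D,I)\lesssim s^{c_1}p_1(R)\quad\text{if }s\ge\max(\vt,R^{-1/4}).
\end{equation}
Indeed, the distance from $0$ to $\partial D$ lies in $[R/4,R]$, which gives the upper bound in the first estimate. For the lower bound, join an arm to a black circuit surrounding the disc of radius $R$. For the second estimate, a path to $I$ contains an arm of length $R/100$, and a crossing as in Lemma~\ref{lem:rsw} between radii $s$ and $1/4$ around a point of $\varphi(I)$. These two events involve disjoint sets of hexagons.

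For $y_0<y_1<y_2<y_3<y_0+2\pi$, Cardy's function is
\[
\mathsf C(y)=\frac{\int_{y_0}^{y_1}\nu(u)\,du}{\int_{y_3-2\pi}^{y_1}\nu(u)\,du},\qquad \nu(u)=\prod_{j=1}^3\Big|\sin\frac{y_j-u}2\Big|^{-2/3}.
\]
Writing $b_j=\cot\frac{y_j-y_0}2$, we have
\begin{equation}\label{eq:pde}
3\partial_0^2\mathsf C=\Big(\sum_{j=1}^3b_j\Big)\partial_0\mathsf C=-\sum_{j=1}^3b_j\,\partial_j\mathsf C.
\end{equation}
The first equality is direct. The second follows from M\"obius invariance: the M\"obius vector field with values $b_1,b_2,b_3$ at $y_1,y_2,y_3$ takes the value $b_1+b_2+b_3$ at $y_0$.

We need Cardy's formula with an error that is uniform in the domain. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:cardy}
There exists $c_2>0$ with the following property. Let $a_0,\dots,a_3$ be simple points of $\partial D$, in counterclockwise order, whose images $\varphi(a_j)=e^{\ii y_j}$ are at mutual distances at least $\eta$. Then
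\[
\big|\p[\text{a black path in $D$ joins $[a_0,a_1]$ to $[a_2,a_3]$}]-\mathsf C(y)\big|\lesssim(\eta^2R)^{-c_2}.
\]
\end{lemma}

\subsection{The hexagonal lattice}

We deduce Theorem~\ref{thm:main} from the following lemma, whose proof is in Section~\ref{sec:step}. It says that $h$ is harmonic for a Markov chain that imitates, with polynomial accuracy, the diffusion of \cite{LSW1}. That diffusion has generator
\[
\mathcal L=3\partial_\vt^2+\cot(\vt/2)\,\partial_\vt .
\]

\begin{lemma}\label{lem:step}
There exists $\gamma\in(0,1/4)$ such that the following holds for every state with $R$ large enough and $R^{-\gamma}\le\vt\le2\pi-R^{-\gamma}$. There is a random state $(D',I')$ with $D'\subsetneq D$ and $h(D,I)=\E[h(D',I')]$, such that $t=\log(R/R')$ and $\xi=\vt'-\vt$ satisfy $t+|\xi|\le R^{-5\gamma}$ and
\[
\big|\E[\xi]-\cot(\vt/2)\E[t]\big|+\big|\E[\xi^2]-6\E[t]\big|\le R^{-5\gamma}\,\E[t].
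\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} on hexagons]
It suffices to show that $p_1(n)\asymp n^{-\alpha}$, where $\alpha=5/48$. We trap $h$ between two barriers. Let
\[
f(\vt)=\sin(\vt/4)^{1/3},\qquad \tilde f(\vt)=\cos(\vt/4)^{1/3}.
\]
Both functions are annihilated by $\mathcal L+\alpha$ on $(0,2\pi)$. Let $\beta=\gamma c_1/2$ and $u=2-\tilde f-f^2-Kf$. Then
\[
(\mathcal L+\alpha+\beta)u=2(\alpha+\beta)-\beta\tilde f+(\alpha-\beta)f^2-6f'^2-K\beta f.
\]
Since $f'\to\infty$ at $0$, we can fix $K$ so that this is at most $-1$ on $(0,2\pi)$. Define
\[
M_\pm(D,I)=R^{-\alpha}f(\vt)\pm R^{-\alpha-\beta}u(\vt).
\]
As $u\ge1-(K+1)f$, for large $R$ we have
\begin{equation}\label{eq:M}
M_+\ge R^{-\alpha-\beta},\qquad M_-\le R^{-\alpha}\big(2f(\vt)-R^{-\beta}\big).
\end{equation}
Fix a large constant $R_0$. We claim that for some $\kappa\ge1$, every state with $R\ge R_0/2$ satisfies
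\begin{equation}\label{eq:claim}
\kappa^{-1}M_-\le h\le\kappa M_+ .
\end{equation}
Taking $I=\partial D$ and using \eqref{eq:h} then gives $p_1(R)\asymp R^{-\alpha}$, as desired.

We choose $\kappa$ so that \eqref{eq:claim} holds when $R_0/2\le R<R_0$. For the upper bound, this is possible by \eqref{eq:M}. For the lower bound, $M_->0$ forces $\vt$ to exceed a positive constant depending on $R_0$. By Beurling's estimate, some path in $D$ then joins $0$ to $I$ inside a disc whose radius depends only on $R_0$. Colouring that disc black bounds $h$ from below.

Now let $R\ge R_0$ and $\eta=R^{-\gamma}$. We argue by induction on the number of hexagons in $D$. None of the largeness conditions on $R_0$ below involves $\kappa$.

\begin{description}
\item[Case 1: $\eta\le\vt\le2\pi-\eta$.]
The first three derivatives of $f$ and $u$ are $O(\eta^{-3})$ on $[\eta/2,2\pi-\eta/2]$. By Lemma~\ref{lem:step} and Taylor's formula,
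\[
\E[M_\pm(D',I')]-M_\pm(D,I)=R^{-\alpha}\,\E[t]\,\Big(\pm R^{-\beta}(\mathcal L+\alpha+\beta)u+O(R^{-2\gamma})\Big).
\]
Since $\beta<2\gamma$, this is non-positive for $M_+$ and non-negative for $M_-$. As $R'\ge R/2$, the induction hypothesis applies to $(D',I')$, and \eqref{eq:claim} follows.

\item[Case 2: $\vt<\eta$.]
By \eqref{eq:h}, $h\lesssim\eta^{c_1}p_1(R)=R^{-\alpha-2\beta+o(1)}$, so $h\le M_+$. Moreover $f(\vt)\le R^{-\gamma/3}$ and $\beta\le\gamma/4$, so $M_-\le0$ by \eqref{eq:M}.

\item[Case 3: $\vt>2\pi-\eta$.]
Let $\eta_1=\eta^{c_1}=R^{-2\beta}$. Applying \eqref{eq:h} to the arc complementary to $I$, we get $h(D,I)=(1-O(\eta_1))h(D,\partial D)$.

Next, cut $\partial D$ into arcs $J$ whose images have lengths in $[\eta_1,3\eta_1]$. For each $J$, consider the event that the origin is joined to $\partial D$ but not to the arc complementary to $J$. These events are disjoint, and there are at least $1/\eta_1$ of them. So one complementary arc $I^*$ satisfies $h(D,I^*)\ge(1-\eta_1)h(D,\partial D)$. Thus
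\[
h(D,I)/h(D,I^*)=1+O(\eta_1).
\]
On the other hand, $f=1+O(\eta_1^2)$ at both states. The value of $\tilde f$ is $O(\eta^{1/3})$ at $(D,I)$ and of order $\eta_1^{1/3}$ at $(D,I^*)$. Since $R^{-\beta}\eta_1^{1/3}=\eta_1^{5/6}$, we obtain
\[
\frac{M_+(D,I)}{M_+(D,I^*)}\ge1+c\eta_1^{5/6},\qquad \frac{M_-(D,I)}{M_-(D,I^*)}\le1-c\eta_1^{5/6},
\]
where all four barrier values are positive. The state $(D,I^*)$ satisfies \eqref{eq:claim} by Case 1, and therefore so does $(D,I)$.\qedhere
\end{description}
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}

We read off the first two moments of a short exploration from approximate martingales, following the method of \cite{LSW2}. Let $\eta=R^{-\gamma}$ and $\eps=R^{-\sigma}$, where $\sigma=\min(c_2/6,1/8)$. We will choose $\gamma$ much smaller than $\sigma$. The exponents $C$ below do not depend on $\gamma$.

Write $I=[a_0,a_1]$, counterclockwise. On the complementary arc, choose simple points $a_2,a_3,a_3'$, in this order, so that the five images under $\varphi$ are at mutual distances $\gtrsim\eta$. This is possible by \eqref{eq:beurling}.

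\paragraph{Revealing one hexagon}
Reveal the hexagon $x$ of $D$ that contains $a_0$. Let $D^+$ be the closure of the component of $D\setminus x$ containing $0$. Its boundary consists of one arc of $\partial x$ and one arc of $\partial D$. Let $I^+$ be the part of $I$ on the second arc, together with the first arc if $x$ is black.

By \eqref{eq:beurling}, $\varphi(D\setminus D^+)$ lies within distance $\delta=CR^{-1/2}$ of $\varphi(a_0)$. The other four points therefore remain on the boundary, and $I^+=[a_0^+,a_1]$ for a simple point $a_0^+\in x$.

A path can leave $D^+$ inside $D$ only through $x$, and $x$ touches $I$. Hence $h(D,I)=\E[h(D^+,I^+)]$. The same identity holds for the probability of a black path from $I$ to $[a_2,a_3]$, or from $I$ to $[a_2,a_3']$.

\paragraph{Stopping the exploration}
Repeat this operation. At each stage, let $t$ be the total decrease of $\log R$, and let $\zeta$ be the total change in the argument of the image of $a_0$. Stop as soon as $t\ge\eps^2$ or $|\zeta|\ge\eps$, and call the resulting state $(D',I')$.

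One operation changes $t$ by $O(\delta^2)$ and $\zeta$ by $O(\delta)$. So $t\le2\eps^2$ and $|\zeta|\le2\eps$ throughout. Let $y_j$ be the initial arguments of the images, and $b_j=\cot\frac{y_j-y_0}2$. Summing \eqref{eq:loewner} over the operations shows that the argument of the image of $a_j$ has changed by
\begin{equation}\label{eq:move}
t\,b_j+O(\eps^3\eta^{-2})\qquad(j=1,2,3),
\end{equation}
and likewise for $a_3'$. In particular, by induction, the five images stay at distances $\gtrsim\eta$, so each operation is as described above. The exploration stops because $D$ is finite. By optional stopping, $h(D,I)=\E[h(D',I')]$, and at the end
\begin{equation}\label{eq:stop}
t+\zeta^2\ge\eps^2 .
\end{equation}

\paragraph{Computing the moments}
Apply optional stopping to the crossing probability from $I$ to $[a_2,a_3]$. Lemma~\ref{lem:cardy}, used at the start and at the end, shows that the expected change of $\mathsf C$ is $O((\eta^2R)^{-c_2})=O(\eps^3)$. The derivatives of $\mathsf C$ of order at most three are $O(\eta^{-C})$, and $|\partial_0\mathsf C|\gtrsim\eta^C$. Expand $\mathsf C$ using \eqref{eq:move} and \eqref{eq:pde}, then divide by $\partial_0\mathsf C$. We get
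\[
\E[\zeta]+\tfrac16(b_1+b_2+b_3)\,\E[\zeta^2-6t]=O(\eta^{-C}\eps^3).
\]
The same holds with $a_3'$ in place of $a_3$, which changes $b_3$ by $\gtrsim\eta$. Subtracting the two equations, we find that $\E[\zeta^2-6t]$ is $O(\eta^{-C}\eps^3)$, and then that $\E[\zeta]$ is too.

Choose $\gamma$ so small that $\eta^{-C}\eps\le R^{-6\gamma}$. Then \eqref{eq:stop} gives $\E[t]\ge\eps^2/8$ for large $R$. Finally, \eqref{eq:move} with $j=1$ reads
\[
\xi=t\cot(\vt/2)-\zeta+O(\eps^3\eta^{-2}).
\]
So $t+|\xi|\lesssim\eps$, and both $\E[\xi]-\cot(\vt/2)\E[t]$ and $\E[\xi^2]-6\E[t]$ are $O(\eta^{-C}\eps)\,\E[t]$. This proves the lemma.\qed

\appendix
\section{Appendix: A uniform rate in Cardy's formula}

Polynomial rates in Cardy's formula were obtained in \cite{MNW,BCL}. We need the dependence on the domain stated in Lemma~\ref{lem:cardy}, so we derive it from Smirnov's observable \cite{Sm}.

The points $a_1,a_2,a_3$ cut $\partial D$ into arcs $\mathsf A_0,\mathsf A_1,\mathsf A_2$, in counterclockwise order and indexed modulo $3$. Let $\Delta$ be the triangle with vertices $1,q,q^2$. Let $\Theta:D\to\Delta$ be the conformal map sending $\mathsf A_j$ to the side opposite $q^j$. By Koebe's distortion theorem, the conformal radius $\varrho$ of $D$ at $\Theta^{-1}(0)$ satisfies $\varrho\gtrsim\eta^2R$. We may assume that $\varrho$ is large.

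Let $z$ be a lattice vertex in $D$ or a simple boundary point. Let $E_j(z)$ be the event that a self-avoiding path of black hexagons from $\mathsf A_{j+1}$ to $\mathsf A_{j+2}$ separates $z$ from $\mathsf A_j$. Put $H_j(z)=\p[E_j(z)]$. We use three facts from Smirnov's proof (see also \cite{We}).
\begin{enumerate}
\item If $z\in\mathsf A_j$ is simple, then $H_j(z)=0$. Moreover, $H_{j+1}(z)$ and $H_{j+2}(z)$ are the two crossing probabilities of $D$ with marked points $z,a_1,a_2,a_3$, and they sum to $1$.
\item Suppose that exactly one of $E_j(z)$ and $E_j(z')$ occurs, and take any path along lattice edges of $D$ from $z$ to $z'$. Then each of the three arcs is joined by a monochromatic path to a hexagon within two steps of this path.
\item For an interior vertex $z$ and an edge vector $e$ at $z$, let $P_j(z,e)=\p[E_j(z+e)\setminus E_j(z)]$. Then $P_{j+1}(z,qe)=P_j(z,e)$.
\end{enumerate}
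Let $F=\sum_jq^jH_j$, extended to $D$ by using a nearest vertex, and let $Y(\zeta)=F(\Theta^{-1}(\zeta))-\zeta$. We show that $|Y|\lesssim\varrho^{-c}$ on $\Delta$. By the first item, this estimate at $\Theta(a_0)$ gives Lemma~\ref{lem:cardy}.

\paragraph{Continuity}
Apply the second item and Lemma~\ref{lem:rsw}, with the disc map centred at $\Theta^{-1}(0)$. Every point of the disc is far from the image of one of the three arcs, and the map from $\Delta$ to the disc is Lipschitz. Therefore $P_j\lesssim\varrho^{-c}$ and
\begin{equation}\label{eq:holder}
|Y(\zeta)-Y(\zeta')|\lesssim\big(|\zeta-\zeta'|+\varrho^{-1/4}\big)^c .
\end{equation}
By the first item, the normal component of $Y$ on each side of $\Delta$ is $O(\varrho^{-c})$.

\paragraph{Approximate holomorphicity}
Let $P=\sum_jq^jP_j$. We have $F(z+e)-F(z)=P(z,e)-P(z+e,-e)$, and the third item gives $\sum_eP(z,e)e=0$. For a smooth function $\chi$ supported away from $\partial D$, summation by parts gives
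\[
\sum_{z,e}F(z)\,e\,\chi(z+e/2)=-\sum_{z,e}P(z,e)\,e\,\big(\chi(z+e/2)-\chi(z)\big).
\]
Expanding $\chi$ on the left, we deduce that
\[
\Big|\int_DF\,\bar\partial\chi\Big|\lesssim\sum_z\sup_{|x-z|\le1}\big(\varrho^{-c}|\nabla\chi(x)|+|\nabla^2\chi(x)|\big).
\]
Take $\chi=(\psi\circ\Theta)\Theta'$, where $\psi$ is supported in $\Delta$ at distance at least $s$ from its boundary, and $s$ is a small negative power of $\varrho$. Koebe's distortion theorem then gives
\begin{equation}\label{eq:weak}
\Big|\int_\Delta Y\,\bar\partial\psi\Big|\lesssim s^{-C}\varrho^{-c}\|\psi\|_{C^2}.
\end{equation}

\paragraph{Reflection}
Extend $Y$ to the plane, as a vector field, by repeated reflection in the sides of $\Delta$. The extension is doubly periodic, and it has mean zero by symmetry. It still satisfies \eqref{eq:holder}, because its jumps across the sides are twice its normal components. It also satisfies \eqref{eq:weak} in every triangle.

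Let $\psi$ be a smooth function on the period torus. With a partition of unity, write $\psi$ as the sum of a function supported at distance at least $s$ from the sides, and of $O(1/s)$ functions supported in discs of radius $O(s)$. The first part is controlled by \eqref{eq:weak}. In each disc we may subtract a constant from $Y$, so by \eqref{eq:holder} the disc contributes $O(s^{1+c}\|\psi\|_{C^1})$. Taking for $s$ a small enough negative power of $\varrho$, we obtain
\[
\Big|\int Y\,\bar\partial\psi\Big|\lesssim\varrho^{-c}\|\psi\|_{C^2}.
\]

Finally, let $\chi_\zeta$ be a smooth probability density supported within distance $s'$ of $\zeta$, with derivatives of order $k$ bounded by $C_ks'^{-2-k}$. On the torus, solve $\bar\partial\psi=\chi_\zeta-\text{(mean of }\chi_\zeta)$ by Fourier series, so that $\|\psi\|_{C^2}\lesssim s'^{-C}$. Since $Y$ has mean zero, the last estimate and \eqref{eq:holder} give
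\[
|Y(\zeta)|\lesssim\varrho^{-c}s'^{-C}+(s'+\varrho^{-1/4})^c.
\]
Choosing for $s'$ a small negative power of $\varrho$ completes the proof of Lemma~\ref{lem:cardy}.\qed

\end{document}
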